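\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\N{\mathbb N}
\def\E{\mathbb E}\def\Prob{\mathbb P}\def\Gm{\mathbb G_m}
\def\om{\omega}\def\ga{\gamma}\def\eps{\varepsilon}\def\la{\lambda}
\def\HH{\mathscr H}\def\rd{\operatorname{rd}}

\title{Cyclotomic numbers of small Weil height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of Loxton's theorem for the Weil height. For each
$B<\frac12\log 2$, every number of height at most $B$ in any abelian extension
of $\Q$ is a quotient of two sums of boundedly many roots of unity. The
corresponding statement holds in the cyclotomic closure of every number field.
We deduce that, below $\frac12\log2$, the closure of the set of heights is
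countable and consists of normalised Mahler measures.

We also show that the least norm of a principal ideal of $\Z[\om_p]$ that is not
fixed by complex conjugation is $\theta_0^{\,p+o(p)}$, where $\theta_0$ is the
smallest PV number. The proofs rest on counting the bases of a field among the
numbers $\xi$ and $\ga\xi$, where $\ga$ is fixed and $\xi$ is a root of unity.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field. Its {\it cyclotomic closure} $k^c$ is obtained by
adjoining all roots of unity, so that $\Q^c$ is the maximal abelian extension of
$\Q$. We write $\om_N$ for a primitive $N$th root of unity, and $\mu_N$ for the
group it generates. If $\ga$ lies in a number field $K$ and has denominator
ideal $\mathfrak b$, its {\it Weil height} is
\[
h(\ga)=\frac1{[K:\Q]}\Bigl(\log \mathrm N\mathfrak b
+\sum_{\sigma:K\to\C}\log\max(1,|\sigma\ga|)\Bigr).
\]
Our subject is the set
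\[
\HH_k=\{h(\ga)\mid\ga\in k^c\},
\]
together with the numbers $\ga$ that give its small elements.

For the Cassels height of a cyclotomic integer, the mean of the squared moduli
of its conjugates, the corresponding set is well understood. It is closed
\cite{SZ}, and McKee, Oh and Smyth \cite{MOS} found all its derived sets. These
results depend on Loxton's theorem \cite{Loxton} that a cyclotomic integer of
bounded Cassels height is a sum of boundedly many roots of unity.

Loxton's theorem does not apply to the Weil height, which permits both
denominators and very large conjugates. For example, if $N$ is not a prime power
then $1/(1-\om_N)$ is a cyclotomic integer with a conjugate of modulus at least
$N/2\pi$, and yet its height tends to $0.3230\ldots$ as $N\to\infty$. Our main
result says that, up to height $\frac12\log2=0.3465\ldots$, taking quotients is
the only new phenomenon.

\begin{theorem}\label{T-1}
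Let $k$ be a number field and let $B<\frac12\log2$. There are an integer $t$ and
a finite set $\mathcal A\subset k$ such that every $\ga\in k^c$ with
$h(\ga)\le B$ has the form
\begin{equation}\label{E-quot}
\ga=\frac{a_1\xi_1+\dots+a_t\xi_t}{b_1\eta_1+\dots+b_t\eta_t},
\end{equation}
where $a_i,b_i\in\mathcal A$ and the $\xi_i,\eta_i$ are roots of unity. In
particular, every element of $\Q^c$ of height at most $B$ is a quotient of two
sums of $O_B(1)$ roots of unity.
\end{theorem}

There is no condition on the conductor of $\ga$, and the range of $B$ does not
depend on $k$. The bound $\frac12\log2$ is the limit of our method. We expect
the conclusion to hold for every $B$, but do not prove this.

To describe $\HH_k$ we need the height of a rational function. Let $R=P/Q$,
where $P,Q$ are coprime Laurent polynomials in $r$ variables over a number field
$L$. For an archimedean place $v$ of $L$, let $m_v$ be the mean of
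$\log\max(|P|_v,|Q|_v)$ over the unit torus. For a finite place $v$, let $m_v$
be the maximum of $\log|a|_v$ over the coefficients $a$ of $P$ and $Q$. Put
\[
h(R)=\sum_v\frac{[L_v:\Q_v]}{[L:\Q]}\,m_v,\qquad
\HH_k^\#=\{h(R)\mid R\in k^c(x_1,\dots,x_r),\ r\ge0\}.
\]
This is a normalised Mahler measure: when $P,Q$ have integer coefficients with
no common factor, $h(R)$ is the logarithmic Mahler measure $m(P-yQ)$.

\begin{theorem}\label{T-2}
In the interval $[0,\frac12\log2)$, the closure of $\HH_k$ coincides with
$\HH_k^\#$. In particular this part of the closure is countable and nowhere
dense. For each $B<\frac12\log2$, only finitely many of the successive derived
sets of $\HH_k$ meet $[0,B]$.
\end{theorem}

Boyd \cite{Boyd} conjectured that the Mahler measures of integer polynomials in
any number of variables form a closed set, and it is suggested in \cite{MOS}
that they form a {\it Thue set}. Theorem \ref{T-2} gives two of the defining
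features of a Thue set, closedness and locally finite derived order, for an
initial segment of $\HH_k^\#$. This segment is not discrete. For instance, the
proof of our next result shows that $\log\theta_0=0.2811\ldots$ is a limit point
of $\HH_\Q$, where $\theta_0=1.3247\ldots$ is the real zero of $x^3-x-1$.

\begin{theorem}\label{T-3}
For an odd prime $p$, let $\nu(p)$ be the least norm of an element
$\beta\in\Z[\om_p]$ for which the ideals $(\beta)$ and $(\overline\beta)$ are
different. Then
\[
\lim_{p\to\infty}\nu(p)^{1/p}=\theta_0 .
\]
\end{theorem}

Thus a prime $q\equiv1\pmod p$ can be a norm from $\Z[\om_p]$ only if
$q\ge\theta_0^{\,p-o(p)}$.

The proof of Theorem \ref{T-1} depends on a result in linear algebra that is
valid over any field.

\begin{theorem}\label{T-bases}
For each $\kappa\in(0,1)$ there are $\delta>0$ and $\ell\in\N$ with the
following property. Let $K=F(\om)$ be a field extension of degree $n$, where
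$\om^g\in F^*$ and $n\ge(1-\delta)g$, and let $\ga\in K$. Suppose that any
$\ell$ or fewer members of the list
\begin{equation}\label{E-list}
1,\ \om,\ \dots,\ \om^{g-1},\quad \ga,\ \ga\om,\ \dots,\ \ga\om^{g-1}
\end{equation}
are linearly independent over $F$. Then the list contains at least
$(4-\kappa)^g$ bases of $K$ over $F$.
\end{theorem}

For suitable cyclotomic extensions, the product formula shows that there are at
most about $(2e^{2h(\ga)})^g$ such bases. Comparing the two estimates produces
the constant $\frac12\log2$. The comparison can be made only when few primes
ramify tamely in $K/F$, but it is uniform in $F$. This uniformity allows us to
treat a general conductor one prime at a time.

\subsection{Background}
The classification of small cyclotomic integers goes back to Robinson
\cite{Robinson}, Cassels \cite{Cassels} and Loxton \cite{Loxton}. Dvornicich and
Zannier \cite{DZ} extended Loxton's theorem to algebraic integers of bounded
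house in $k^c$, and Theorem \ref{T-1} is modelled on their statement. Recent
work on the house includes \cite{B1,B2}.

For the Weil height, attention has centred on lower bounds. Schinzel
\cite{Schinzel} proved that $h(\ga)\ge\frac12\log\frac{1+\sqrt5}2$ for nonzero
$\ga\in\Q^c$ with $|\ga|\ne1$. Amoroso and Dvornicich \cite{AD} showed that the
positive elements of $\HH_\Q$ are at least $\frac1{12}\log5$, gave an example of
height $\frac1{12}\log7=0.1621\ldots$, and applied their bound to norms. Their
constant was improved in \cite{IMPW}, and Okazaki \cite{Okazaki} has now shown
that their example is extremal. This gives $7^{1/12}=1.176\ldots$ as a lower
bound for the limit in Theorem \ref{T-3}. Amoroso and Zannier \cite{AZ} proved
that $0$ is isolated in every $\HH_k$. Towards Boyd's conjecture, Smyth
\cite{Smyth2} proved closedness for integer polynomials of bounded length.

Theorem \ref{T-bases} says, in effect, that a certain linear code achieves
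capacity on the erasure channel. The idea of deducing such statements from
symmetry and the theory of influences is due to Kudekar et al.\ \cite{KKMPSU}.
Their theorem requires a doubly transitive group, which we do not have. We use
instead Friedgut's junta theorem \cite{Friedgut}, together with a tiling
argument of the kind familiar from entropy theory \cite{OW}.

Twice we use ultraproducts, along a fixed nonprincipal ultrafilter on $\N$, to
avoid keeping track of constants. There the word `finite' always has its
ordinary meaning, and ordinary integers are called {\it standard}. Results about
the factors apply to the ultraproduct by \L o\'s's theorem.

\section{Proof of Theorem \ref{T-bases}}

Put $G=\Z/g\Z$ and $E=G\times\{0,1\}$, and label the list \eqref{E-list} by
$v_{(a,i)}=\om^a\ga^i$ for $0\le a<g$. Multiplication by $\om$ permutes the
lines $Fv_e$ according to translation by $1$ in $G$. For $\Psi\subseteq G$ put
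$E_\Psi=\Psi\times\{0,1\}$.

A random subset $S\subseteq E$ has {\it density} $\la$ if it contains each
element independently with probability $\la$. We write $\langle S\rangle$ for
the $F$-span of the $v_e$ with $e\in S$, and
\[
Z(S)=\Bigl\{x\in F^E\Bigm| x_e=0\text{ for }e\notin S,\ \
\sum_e x_ev_e=0\Bigr\}
\]
for the space of relations among them.

The first lemma is the usual argument for Harder--Narasimhan semistability.

\begin{lemma}\label{L-stable}
If $S$ has density $\la$, then for every $F$-subspace $V$ of $K$,
\[
\E\dim(V\cap\langle S\rangle)\le\frac{2\la g}{n}\dim V .
\]
\end{lemma}

\begin{proof}
Call the left side $\psi(V)$. It takes finitely many values, and satisfies
$\psi(\om V)=\psi(V)$ and
\[
\psi(V+V')+\psi(V\cap V')\ge\psi(V)+\psi(V').
\]
Hence the nonzero subspaces that maximise $\psi(V)/\dim V$ are closed under sums
and under multiplication by $\om$. As $K=F[\om]$ is a field, $K$ is one of them.
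Finally, $\psi(K)\le\E|S|=2\la g$.
\end{proof}

If $X$ is a function on subsets of $E$, the {\it influence} of $e$ is
$I_e=\Prob\bigl(X(S\cup\{e\})\ne X(S\setminus\{e\})\bigr)$. We need Friedgut's
theorem \cite{Friedgut} for functions with an arbitrary set of values. His proof
applies, as we now check.

\begin{lemma}\label{L-junta}
Let $S$ have density $\la\in[\frac14,\frac12]$, let $\eta>0$, and suppose that
$\sum_eI_e\le I$. Then there are a set $J\subseteq E$, of size bounded in terms
of $I$ and $\eta$, and a function $X'$ of $S\cap J$, taking values among those
of $X$, such that $\Prob(X\ne X')\le\eta$.
\end{lemma}

\begin{proof}
Identify the values of $X$ with orthonormal vectors, and let
$X=\sum_{A\subseteq E}X_A$ be the orthogonal Fourier--Walsh expansion. The
function $D_eX=\sum_{A\ni e}X_A$ has length at most $\sqrt2$, and vanishes
outside an event of probability $I_e$. Therefore $\sum_A|A|\,\|X_A\|_2^2\le2I$.

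By the hypercontractive inequality \cite[Chapter 10]{OD}, there is an absolute
constant $\rho\in(0,1)$ such that the operator $Tu=\sum_A\rho^{|A|}u_A$
satisfies $\|Tu\|_2\le\|u\|_{4/3}$. As $T$ is a positive operator, this also
holds for vector-valued $u$. Taking $u=D_eX$ gives
\[
\sum_{A\ni e}\rho^{2|A|}\|X_A\|_2^2\le2I_e^{3/2}.
\]
Let $J=\{e\mid I_e\ge\tau\}$, so that $|J|\le I/\tau$. Separating the sets with
$|A|>m$ from the others, we get
\[
\sum_{A\not\subseteq J}\|X_A\|_2^2\le\frac{2I}m+2\rho^{-2m}\tau^{1/2}I\le\eta,
\]
on choosing first $m$ large and then $\tau$ small. The left side equals
$\Prob(X(S)\ne X(S'))$, where $S'$ is obtained from $S$ by resampling outside
$J$. Fix a value of $S'\setminus J$ for which the conditional probability is at
most $\eta$, and take $X'=X(S')$.
\end{proof}

\begin{prop}\label{P-null}
For each $\eps\in(0,\frac18]$ there is an $\ell$ with the following property. If
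$n\ge(1-\eps)g$, and any $\ell$ or fewer of the $v_e$ are linearly independent,
then a random set $S$ of density $\frac12-2\eps$ satisfies
$\E\dim Z(S)\le\eps g$.
\end{prop}

\begin{proof}
Suppose not, and take the ultraproduct of counterexamples for $\ell=1,2,\dots$,
keeping the same notation. Then $G$ is an abelian group, and any finitely many
of the $v_e$ are linearly independent. Expectations are hyperreal, and we ignore
infinitesimal errors in inequalities between bounded quantities.

For a nonempty finite set $\Psi\subset G$, let $X_\Psi(S)$ be the projection of
$Z(S)$ to $F^{E_\Psi}$, and let $\phi_\la(\Psi)=\E\dim X_\Psi$ at density $\la$.
The space $X_\Psi(S)$ increases with $S$. So $\phi_\la(\Psi)$ increases with
$\la$, and it is unchanged by translating $\Psi$.

Choose a set of coordinates that form a basis of the dual of $Z(S)$. The number
of these that lie in $E_{\Psi+a}$ is at most $\dim X_{\Psi+a}$. Summing over
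$a\in G$ and taking expectations, we find that
\begin{equation}\label{E-lower}
\frac{\phi_\la(\Psi)}{|\Psi|}\ge\frac{\E\dim Z(S)}g\ge\eps
\qquad(\la\ge\tfrac12-2\eps).
\end{equation}

A {\it box} is a set $\{0,\dots,m-1\}^s\times T$ in a finitely generated
subgroup of $G$, where that subgroup has been identified with $\Z^s\times T$ and
$T$ is finite. For real $\la\in[\frac12-2\eps,\frac12-\eps]$, let $d(\la)$ be
the infimum, over all boxes, of the standard part of $\phi_\la(\Psi)/|\Psi|$.
This is a nondecreasing function, and by \eqref{E-lower} its values lie in
$[\eps,2]$. Put $\eta=\eps^2/9$. We can choose $\la_0<\la_1$ in this interval
with $d(\la_1)\le D+\eta$, where $D=d(\la_0)$, and then a box $\Psi$ with
$\phi_{\la_1}(\Psi)\le(D+2\eta)|\Psi|$. For every $\la\in[\la_0,\la_1]$ and
every box $\Phi$ we then have
\begin{equation}\label{E-boxes}
\phi_\la(\Psi)\le(D+2\eta)|\Psi|,\qquad\phi_\la(\Phi)\ge D|\Phi| .
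\end{equation}

The space $X_\Psi(S)$ can change, on adding an element to $S$, only by
increasing its dimension. So its influences satisfy
\[
\sum_eI_e\le\sum_e\E\bigl(\dim X_\Psi(S\cup\{e\})
-\dim X_\Psi(S\setminus\{e\})\bigr)=\frac{d}{d\la}\phi_\la(\Psi).
\]
By the mean value theorem, the right side is at most $2|\Psi|/(\la_1-\la_0)$ for
some hyperreal $\la\in[\la_0,\la_1]$. Fix this density. Lemma \ref{L-junta} and
translation invariance give a finite set $J\subset G$ containing $\Psi$, and for
each $a\in G$ a random subspace $X'_a$ of $F^{E_{\Psi+a}}$, depending only on
$S\cap E_{J+a}$, such that
\begin{equation}\label{E-approx}
\Prob(X'_a\ne X_{\Psi+a})\le\eta .
\end{equation}

Let $H$ be a finitely generated subgroup of $G$ containing both $J$ and the
subgroup used to define $\Psi$. Tile $H$ by disjoint translates $\Psi+a$. Given
a box $\Phi$ in $H$, call such a tile {\it interior} if $J+a\subseteq\Phi$. Take
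$\Phi$ so large that the interior tiles cover all but at most $\eta|\Phi|$ of
its points, and put
\[
V=\{x\in F^{E_\Phi}\mid x|_{E_{\Psi+a}}\in X'_a
\text{ for every interior tile }\Psi+a\}.
\]
This random space depends only on $S\cap E_\Phi$. By \eqref{E-boxes} and
\eqref{E-approx} we have $\E\dim X'_a\le(D+4\eta)|\Psi|$, and so
\begin{equation}\label{E-V1}
\E\dim V\le(D+6\eta)|\Phi| .
\end{equation}
An interior tile imposes no condition on $X_\Phi$ when $X'_a=X_{\Psi+a}$, and at
most $2|\Psi|$ conditions otherwise. Therefore
\begin{equation}\label{E-V2}
\E\dim(V\cap X_\Phi)\ge(D-2\eta)|\Phi| .
\end{equation}

As $\Phi$ is finite, the map $\iota:F^{E_\Phi}\to K$ given by
$\iota(x)=\sum x_ev_e$ is injective. By the definition of $Z(S)$, it sends
$X_\Phi$ into $\langle S\setminus E_\Phi\rangle$. Conditionally on
$S\cap E_\Phi$, the space $\iota(V)$ is fixed, while $S\setminus E_\Phi$ can be
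enlarged to a random subset of $E$ of density $\la$. Since
$2\la g/n\le(1-2\eps)/(1-\eps)\le1-\eps$, Lemma \ref{L-stable} gives
\[
\E\dim(V\cap X_\Phi)\le(1-\eps)\,\E\dim V .
\]
With \eqref{E-V1} and \eqref{E-V2} this yields $\eps D\le8\eta<\eps^2$, which
contradicts $D\ge\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-bases}]
Let $\delta=\eps$ be small, and let $\ell$ be at least as large as in
Proposition \ref{P-null}. Any $n+1$ members of the list are dependent, so
$g\ge n\ge\ell$. By increasing $\ell$ we may thus assume that $g$ is large.

Let $S$ have density $\frac12-2\eps$. By the inequalities of Markov and
Chebyshev, with probability at least $\frac14$ we have both
$\dim Z(S)\le2\eps g$ and $|S|\ge(1-5\eps)g$. Such a set can be turned into a
basis by deleting at most $2\eps g$ elements and then adding at most $7\eps g$.
No single set has probability more than $(\frac12+2\eps)^{2g}$. Hence the number
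of bases is at least
\[
\frac14\Bigl(\frac12+2\eps\Bigr)^{-2g}\Big/\sum_{i\le9\eps g}\binom{2g}i ,
\]
which exceeds $(4-\kappa)^g$ for $\eps$ small and $g$ large in terms of
$\kappa$.
\end{proof}

\section{Proof of Theorem \ref{T-1}}

We start with a relative statement. Here $\rd(K)$ denotes the root discriminant
of $K$.

\begin{prop}\label{P-rel}
For each $B<\frac12\log2$ there are $\delta>0$ and $\ell\in\N$ with the
following property. Let $F$ be any number field, let $\om$ be a root of unity
with $\om^g\in F$, and let $K=F(\om)$. Suppose that
\[
[K:F]\ge(1-\delta)g\qquad\text{and}\qquad\rd(K)\ge e^{-\delta}g\,\rd(F).
\]
Then for every $\ga\in K$ with $h(\ga)\le B$, some $\ell$ or fewer members of
\eqref{E-list} are linearly dependent over $F$.
\end{prop}

\begin{proof}
Put $n=[K:F]$ and $d=[K:\Q]$, and let $b$ be the number of bases in
\eqref{E-list}. For each such basis let $\Delta\in F^*$ be its discriminant. All
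members of the list lie in $\mathfrak b^{-1}$, where $\mathfrak b$ is the
denominator ideal of $\ga$. So $\Delta$ lies in
$\mathfrak d_{K/F}\,\mathrm N_{K/F}(\mathfrak b)^{-2}$, where
$\mathfrak d_{K/F}$ is the relative discriminant. Thus
\begin{equation}\label{E-disc}
|\mathrm N_{F/\Q}\Delta|\ge
\bigl(\rd(K)/\rd(F)\bigr)^{d}(\mathrm N\mathfrak b)^{-2}.
\end{equation}

For an embedding $\tau:F\to\C$, consider the $n\times2g$ matrix
$U=(\sigma v_e)$, where $\sigma$ runs over the extensions of $\tau$ to $K$. The
Cauchy--Binet formula and Hadamard's inequality give
\[
\sum_{\text{bases}}|\tau\Delta|=\det(UU^*)
\le\prod_{\sigma|\tau}g\bigl(1+|\sigma\ga|^2\bigr)
\le\prod_{\sigma|\tau}2g\max(1,|\sigma\ga|)^2 .
\]
Apply the AM-GM inequality to the left side, multiply over all $\tau$, and use
\eqref{E-disc}. Taking $d$th roots, we obtain
\[
b^{1/n}\le2e^{2h(\ga)}\,\frac{g\,\rd(F)}{\rd(K)}\le2e^{2B+\delta}.
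\]
As $2e^{2B}<4$, we can choose $\kappa$, and then $\delta$ no larger than in
Theorem \ref{T-bases}, so that $2e^{2B+\delta}<4-\kappa$. Since $n\le g$, we get
$b<(4-\kappa)^g$, and Theorem \ref{T-bases} gives the result.
\end{proof}

Next we show that it is enough to bound the number of terms in \eqref{E-quot}.

\begin{lemma}\label{L-coeff}
Given $k$, $B$ and $t$, there is a finite set $\mathcal A\subset k$ with the
following property. If $h(\ga)\le B$, and $\ga$ has the form \eqref{E-quot} with
$a_i,b_i\in k$, then it has this form with the same roots of unity and with
$a_i,b_i\in\mathcal A$.
\end{lemma}

\begin{proof}
We may assume that $\ga\ne0$. Take such a representation with as few nonzero
coefficients as possible, and discard the other terms. The remaining $\xi_i$ are
linearly independent over $k$, and so are the remaining $\eta_j$. So any
nontrivial $k$-linear relation among the $\xi_i$ and $\ga\eta_j$ gives a
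representation of $\ga$, and must involve all the terms. The relation is
therefore unique up to a scalar.

It follows that the conjugates over $k$ of the vector $(\xi_i,\ga\eta_j)$ span a
hyperplane. The coefficient vector $(a_i,-b_j)$ is thus proportional to the
vector of signed maximal minors of a matrix with fewer than $2t$ rows, each row
being one of these conjugates. Its projective height is at most
$2tB+\log(2t)!$, and Northcott's theorem completes the proof.
\end{proof}

Write $K_N=k(\om_N)$.

\begin{lemma}\label{L-fields}
Given $k$ and $\delta>0$, there is an integer $M_0$ such that the following hold
whenever $M_0\mid M\mid N$. Here $\Sigma$ is the set of primes dividing $N$ but
not $M$, and $g=N/M$.
\begin{itemize}
\item[(i)] $[K_N:K_M]=g\prod_{q\in\Sigma}(1-1/q)$, and
$K_M\cap K_{M'}=K_{\gcd(M,M')}$ if $M_0\mid M'$.
\item[(ii)] $\rd(K_N)\ge e^{-\delta/2}g\,\rd(K_M)\prod_{q\in\Sigma}q^{-1/(q-1)}$.
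\item[(iii)] If $s$ is less than every prime in $\Sigma$, then any $s$ elements
of $\mu_N$ that are distinct modulo $\mu_M$ are linearly independent over $K_M$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $c(N)=\rd(K_N)/\rd(\Q(\om_N))\ge1$. For $M\mid N$ the different of
$K_N/\Q(\om_N)$ divides that of $K_M/\Q(\om_M)$, so $c(N)\le c(M)$. Choose $M_0$
such that $c(M_0)\le e^{\delta/2}\inf_Nc(N)$ and
$k\cap\Q^c\subseteq\Q(\om_{M_0})$. The first condition gives (ii), because
$\rd(\Q(\om_N))=N\prod_{q\mid N}q^{-1/(q-1)}$. By the second, $K_M$ and $\Q^c$
are linearly disjoint over $\Q(\om_M)$, which gives (i).

Moreover, $K_N$ is the tensor product over $K_M$ of the fields $K_M(\om_{q^a})$,
where $q^a$ exactly divides $N$. If $q\mid M$, then representatives of
$\mu_{q^a}$ modulo $\mu_M$ form a basis of the corresponding factor. If
$q\in\Sigma$, then any fewer than $q$ elements of $\mu_{q^a}$ are linearly
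independent over $\Q$, and hence over $K_M$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T-1}]
Take $\delta$ and $\ell$ from Proposition \ref{P-rel}, and $M_0$ from Lemma
\ref{L-fields}. If the theorem fails, then by Lemma \ref{L-coeff} there are
nonzero $\ga_j\in K_{N_j}$ with $h(\ga_j)\le B$, such that $\ga_j$ has no
representation \eqref{E-quot} with coefficients in $k$ and $t\le j$. We may
assume that $M_0\,j!$ divides $N_j$.

Pass to the ultraproduct. We obtain a hyperinteger $N$, divisible by every
standard positive integer, and an element $\ga\in K_N$. From now on $K_M$ and
$\mu_M$ denote ultraproducts, and $\mu=\mu_N$. We shall show that $\ga$ is a
quotient of two finite linear combinations of elements of $\mu$, with
coefficients in the ultrapower $K_1$ of $k$. This contradicts the choice of the
$\ga_j$.

\smallskip
{\it Step 1: finitely many large primes.}
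Let $\Sigma$ be a finite, possibly empty, set of nonstandard prime factors of
$N$. Let $M_\Sigma$ be the least common multiple of $M_0$ and all the prime
factors of $N$ outside $\Sigma$. Put
\[
F_\Sigma=\bigcup_mK_{mM_\Sigma},\qquad
\mu_\Sigma=\bigcup_m\mu_{mM_\Sigma},
\]
where $m$ runs over the standard positive integers. The group $\mu/\mu_\Sigma$
is torsion-free. By Lemma \ref{L-fields}(iii), elements of $\mu$ in distinct
cosets of $\mu_\Sigma$ are linearly independent over $F_\Sigma$. In particular
$\mu\cap F_\Sigma=\mu_\Sigma$.

Hence the ring $F_\Sigma[\mu]$ is a directed union of Laurent polynomial rings
over $F_\Sigma$, one for each finitely generated subgroup of $\mu/\mu_\Sigma$.
Each of these rings is a free module over the smaller ones, so coprime elements
remain coprime in the larger rings. Thus a nonzero element of the fraction field
of $F_\Sigma[\mu]$ has an expression $P/Q$ in lowest terms, and the pair $(P,Q)$
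is unique up to a factor in $F_\Sigma^*\mu$.

By Lemma \ref{L-fields}(i) and (ii), Proposition \ref{P-rel} applies to
$K_N/K_{M_\Sigma}$, with $\om=\om_N$ and $g=N/M_\Sigma$. It gives a nontrivial
relation $P=\ga Q$ with at most $\ell$ terms, and $Q\ne0$ by Lemma
\ref{L-fields}(iii). So, if $r(\Sigma)$ is the least $r$ such that
$\ga\in F_\Sigma(\xi_1,\dots,\xi_r)$ for some $\xi_i\in\mu$, then
\[
r(\Sigma)\le\ell\qquad\text{for every }\Sigma.
\]

\smallskip
{\it Step 2: one more prime.}
Fix $\Sigma$ with $r(\Sigma)$ maximal. Write $\ga=P/Q$ in lowest terms in
$F_\Sigma[\mu]$. Express each of $P$ and $Q$ as a linear combination of elements
of $\mu$ that are distinct modulo $\mu_\Sigma$, and scale so that one
coefficient of $Q$ is $1$. Choose $M=mM_\Sigma$ such that all the coefficients
lie in $K_M$. Let $a$ be any nonzero coefficient. We claim that every
nonstandard prime factor $q$ of $M$ satisfies
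\begin{equation}\label{E-mono}
q\nmid M_0,\qquad q^2\nmid M,\qquad a\in\mu_q\,K_{M/q}.
\end{equation}

The first two statements are clear. For the third, put
$\Sigma'=\Sigma\cup\{q\}$, so that $F_{\Sigma'}\subset F_\Sigma$. Write
$\ga=P'/Q'$, where $P',Q'$ are coprime Laurent polynomials over $F_{\Sigma'}$ in
$r(\Sigma')$ elements $\xi_i$ of $\mu$. Since $r(\Sigma')\le r(\Sigma)$, the
$\xi_i$ are multiplicatively independent modulo $\mu_\Sigma$: otherwise $\ga$
would lie in a field generated over $F_\Sigma$ by fewer than $r(\Sigma)$
elements of $\mu$. So the $\xi_i$ are independent variables over $F_\Sigma$, and
$P'/Q'$ is also in lowest terms in $F_\Sigma[\mu]$.

Therefore $(P,Q)=c\xi(P',Q')$ with $c\in F_\Sigma^*$ and $\xi\in\mu$. Comparing
terms, we see that all nonzero coefficients of $P$ and $Q$ lie in
$c\mu F_{\Sigma'}^*$. One of them is $1$, so $a=\zeta a'$ with $\zeta\in\mu$ and
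$a'\in F_{\Sigma'}$. Now $\zeta\in\mu\cap F_\Sigma=\mu_q\,\mu_{\Sigma'}$, and so
we may take $\zeta\in\mu_q$. Then $a'\in K_M\cap F_{\Sigma'}=K_{M/q}$, by Lemma
\ref{L-fields}(i). This proves \eqref{E-mono}.

\smallskip
{\it Step 3: all primes together.}
The prime factors of $M$ for which \eqref{E-mono} fails form an internal set. If
this set is nonempty then it has a largest element, which is standard by Step 2.
Let $M_1$ be the largest divisor of $M$ composed of these primes. Every standard
prime divides $M$ to a standard power, so $M_1$ is standard. It is a multiple of
$M_0$.

Choose, internally, an element $\zeta_q\in\mu_q$ with $\zeta_qa\in K_{M/q}$ for
each prime $q$ dividing $M/M_1$. As $\zeta_{q'}\in K_{M/q}$ for $q'\ne q$, the
element $a\prod_q\zeta_q$ of $K_M$ lies in every $K_{M/q}$. By Lemma
\ref{L-fields}(i) it lies in $K_{M_1}$. Since $M_1$ is standard, $a$ is a finite
$K_1$-linear combination of elements of $\mu$. This holds for each of the
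finitely many coefficients of $P$ and $Q$, and so we have the required
contradiction.

\smallskip
When $k=\Q$ we can clear denominators so that $\mathcal A\subset\Z$, and then
repeat terms. This gives the last statement of the theorem.
\end{proof}

\section{Proof of Theorem \ref{T-2}}

A sequence of torsion points of $\Gm^r$ is {\it strict} if each proper algebraic
subgroup contains only finitely many of its terms. We use three standard facts
about a strict sequence $(\xi_j)$ and a fixed number field $L$.
\begin{itemize}
\item Each proper subvariety contains only finitely many terms \cite{Laurent}.
\item At an archimedean place of $L$, the conjugates of $\xi_j$ over $L$ become
equidistributed on the unit torus \cite{Bilu,Yuan}.
\item At a finite place $v$ they equidistribute to the Gauss point
\cite{CL,Yuan}. Thus, for a fixed Laurent polynomial $P$ over $L$, the values of
$|P|_v$ at these conjugates converge in distribution to the largest $v$-adic
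modulus of a coefficient of $P$.
\end{itemize}

The next result is essentially known; compare \cite{CLT,DHS}. We include a
proof, which uses an auxiliary polynomial in the manner of Dimitrov
\cite{Dimitrov}.

\begin{prop}\label{P-limit}
If $R\in\overline\Q(x_1,\dots,x_r)$ and $(\xi_j)$ is strict, then
$h(R(\xi_j))\to h(R)$.
\end{prop}

\begin{proof}
Write $R=P/Q$ over $L$, as in the introduction. Put
$u_v=\log\max(|P|_v,|Q|_v)$ and $n_v=[L_v:\Q_v]/[L:\Q]$, and let $\E_{v,j}$
denote the mean over the conjugates of $\xi_j$ in $\overline{L}_v$. For large
$j$,
\[
h(R(\xi_j))=\sum_vn_v\,\E_{v,j}u_v .
\]
At finite places $u_v\le m_v$, while at archimedean places $u_v$ is upper
semicontinuous. Hence $\limsup h(R(\xi_j))\le h(R)$.

For the other direction, let $Y\subset\Gm^r$ be the union of the conjugates over
$\Q$ of the set $P=Q=0$. It is empty or has dimension at most $r-2$. Let $s$ be
large and put $D=s^{r+1}$. We claim that there is a nonzero polynomial $W$, with
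coefficients in $\{0,\pm1\}$ and degree less than $D$ in each variable, which
vanishes to order at least $s$ at every point of $Y$.

If $Y$ is empty, take $W=1$. Otherwise, by Noether normalisation, $\Q[Y]$ is a
finite module over a polynomial ring in at most $r-2$ variables. Fix module
generators, and matrices expressing multiplication by each $x_i$ in terms of
them. Consider the $2^{D^r}$ polynomials with coefficients in $\{0,1\}$ and
degree less than $D$ in each variable. Their partial derivatives of order less
than $s$ have length at most $D^{r+s}=e^{O(D)}$. After multiplication by a fixed
common denominator, the restriction of such a derivative to $Y$ is a combination
of the generators whose coefficients are integer polynomials of degree $O(D)$
and length $e^{O(D)}$. So the family of all these restrictions takes at most
$\exp O(s^rD^{r-1})<2^{D^r}$ values. The difference of two polynomials giving
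the same family proves the claim.

Let $c\ge1$ be an integer bounding the order of the ideal $(P,Q)$ along each
exceptional divisor of its normalised blow-up. This does not depend on $s$.
These divisors have their centres in $Y$, so $W$ has order at least $s$ along
each of them. Hence $W^c$ is integral over the ideal $(P,Q)^s$. Evaluating an
equation of integral dependence shows that, at torsion points where $W\ne0$,
\[
u_v-\frac cs\log|W|_v\ge-C_v ,
\]
for constants $C_v$ of which all but finitely many are zero.

For large $j$ we have $W(\xi_j)\ne0$, and the product formula gives
\[
h(R(\xi_j))=\sum_vn_v\,\E_{v,j}\Bigl(u_v-\frac cs\log|W|_v\Bigr).
\]
Discard the finite places with $C_v=m_v=0$, whose contributions are nonnegative.
At each of the finitely many others, apply equidistribution and Fatou's lemma.
The result is
\[
\liminf h(R(\xi_j))\ge h(R)-\frac cs\,m(W)\ge h(R)-\frac{cr(r+1)\log s}s .
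\]
Now let $s\to\infty$.
\end{proof}

We combine this with an induction on torsion cosets, like those in
\cite{Smyth2,MOS}. A {\it torsion coset} is a translate of a subtorus by a
torsion point.

\begin{proof}[Proof of Theorem \ref{T-2}]
By Proposition \ref{P-limit}, $\HH_k^\#$ is contained in the closure of $\HH_k$.
Fix $B<B'<\frac12\log2$. Theorem \ref{T-1} gives a finite set of fractions
$R=P/Q$ over $k$ such that each $\ga\in k^c$ with $h(\ga)\le B'$ is the value of
one of them at a torsion point where $Q\ne0$.

Let $C$ be a torsion coset on which $Q$ does not vanish identically. Identifying
$C$ with a power of $\Gm$, we obtain a rational function $R|_C$ over $k^c$. By
Proposition \ref{P-limit}, its height does not depend on the identification. Let
$T_s$ be the set of all the numbers $h(R|_C)$ with $\dim C\ge s$. Then
\[
\HH_k\cap[0,B']\subseteq T_0\subseteq\HH_k^\#,
\]
and $T_s$ is empty for large $s$. It is enough to show that every limit point of
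$T_s$ lies in $T_{s+1}$. For then $T_0$ is closed, and the part of the $s$th
derived set of $\HH_k$ in $[0,B]$ is contained in $T_s$.

So let $x$ be the limit of distinct numbers $h(R|_{C_j})$ with $\dim C_j\ge s$.
We may assume that $R$ is fixed. Let $C$ be a torsion coset of least dimension
that contains infinitely many $C_j$, and discard the other $C_j$. As the $C_j$
are distinct, $\dim C\ge s+1$. List the proper torsion subcosets of $C$ as
$D_1,D_2,\dots$. Each of them contains only finitely many $C_j$.

By Proposition \ref{P-limit} we can choose a torsion point $\xi_j\in C_j$ with
$Q(\xi_j)\ne0$ and
\[
|h(R(\xi_j))-h(R|_{C_j})|<1/j,
\]
such that $\xi_j\notin D_i$ whenever $i\le j$ and $C_j\not\subseteq D_i$. The
sequence $(\xi_j)$ is strict in $C$. A second application of Proposition
\ref{P-limit} gives $x=h(R|_C)\in T_{s+1}$.
\end{proof}

\section{Proof of Theorem \ref{T-3}}

For a Laurent polynomial $P$, write
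$P^*(x_1,\dots,x_r)=P(x_1^{-1},\dots,x_r^{-1})$. Suppose that $P$ has integer
coefficients, is primitive, and is coprime to $P^*$. Since $|P|=|P^*|$ on the
unit torus, we have $h(P/P^*)=m(P)$. If moreover $P$ is not $\pm$ a monomial,
then
\begin{equation}\label{E-Smyth}
h(P/P^*)=m(P)\ge\log\theta_0 .
\end{equation}
Indeed, $P(x,x^n,\dots,x^{n^{r-1}})$ is nonreciprocal for large $n$, so its
measure is at least $\log\theta_0$ by Smyth's theorem \cite{Smyth1}, and these
measures tend to $m(P)$ by Lawton's theorem \cite{Lawton}.

\begin{proof}[Proof of Theorem \ref{T-3}]
First take $\beta=\om_p^3-\om_p-1$. Its norm is $\prod|\theta^p-1|$, the product
being over the zeros $\theta$ of $x^3-x-1$, and so it is asymptotic to
$\theta_0^{\,p}$. By Proposition \ref{P-limit},
$h(\beta/\overline\beta)\to\log\theta_0>0$. All conjugates of
$\beta/\overline\beta$ have modulus $1$, so for large $p$ it is not a unit. Thus
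$\limsup\nu(p)^{1/p}\le\theta_0$. (These heights are rational multiples of
logarithms of integers, whereas $\theta_0$ is a unit. So $\log\theta_0$ is a
limit point of $\HH_\Q$, as stated in the introduction.)

Now suppose that $B<\log\theta_0$, and that for infinitely many $p$ there is a
$\beta_p\in\Z[\om_p]$ of norm at most $e^{B(p-1)}$ with
$(\beta_p)\ne(\overline{\beta_p})$. Then $\ga_p=\beta_p/\overline{\beta_p}$ is
not a root of unity. Its denominator ideal divides $(\overline{\beta_p})$, and
so $h(\ga_p)\le B<\frac12\log2$.

For large $p$, Proposition \ref{P-rel} applies with $F=\Q$, $\om=\om_p$ and
$g=p$, and any $\ell$ distinct powers of $\om_p$ are linearly independent. Using
Lemma \ref{L-coeff} and passing to a subsequence, we get $\ga_p=R(\xi_p)$, where
$R\in\Q(x_1,\dots,x_r)$ is fixed, $\xi_p\in\mu_p^r$, and the denominator of $R$
does not vanish at $\xi_p$.

Replace $\Gm^r$ by a subtorus of least dimension that contains infinitely many
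$\xi_p$. Its dimension is positive, because $\ga_p\notin\Q$. A point of large
prime order in a given algebraic subgroup lies in the identity component. So we
may assume that $(\xi_p)$ is strict, with $R$ still defined over $\Q$.

Since $\ga_p\overline{\ga_p}=1$ and the $\xi_p$ are Zariski dense, we have
$RR^*=1$. By unique factorisation, $R$ is $\pm$ a monomial times $P/P^*$, where
$P$ is a primitive integer polynomial coprime to $P^*$. As $\ga_p$ is not a root
of unity, $P$ is not $\pm$ a monomial. Proposition \ref{P-limit} and
\eqref{E-Smyth} now give
\[
B\ge\lim h(\ga_p)=h(P/P^*)\ge\log\theta_0,
\]
which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} F. Amoroso and R. Dvornicich, A lower bound for the height in
abelian extensions, \emph{J. Number Theory} 80 (2000), 260--272.

\bibitem{AZ} F. Amoroso and U. Zannier, A relative Dobrowolski lower bound over
abelian extensions, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 29 (2000), 711--727.

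\bibitem{B1} J. Bajpai, S. Das, K. S. Kedlaya, N. H. Le, M. Lee, A. Leudi\`ere
and J. Mello, The exceptional set in Cassels's theorem on small cyclotomic
integers, arXiv:2510.20435.

\bibitem{B2} J. Bajpai, S. Das, K. S. Kedlaya and J. Mello, On the
classification of small cyclotomic integers, arXiv:2609.05853.

\bibitem{Bilu} Yu. Bilu, Limit distribution of small points on algebraic tori,
\emph{Duke Math. J.} 89 (1997), 465--476.

\bibitem{Boyd} D. W. Boyd, Speculations concerning the range of Mahler's
measure, \emph{Canad. Math. Bull.} 24 (1981), 453--469.

\bibitem{Cassels} J. W. S. Cassels, On a conjecture of R. M. Robinson about sums
of roots of unity, \emph{J. Reine Angew. Math.} 238 (1969), 112--131.

\bibitem{CL} A. Chambert-Loir, Mesures et \'equidistribution sur les espaces de
Berkovich, \emph{J. Reine Angew. Math.} 595 (2006), 215--235.

\bibitem{CLT} A. Chambert-Loir and A. Thuillier, Mesures de Mahler et
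\'equidistribution logarithmique, \emph{Ann. Inst. Fourier} 59 (2009),
977--1014.

\bibitem{DHS} P. Destic, N. Hultberg and M. Szachniewicz, Continuity of heights
in families and complete intersections in toric varieties, preprint, 2024.

\bibitem{Dimitrov} V. Dimitrov, Convergence to the Mahler measure and the
distribution of periodic points for algebraic $\Z^d$-actions, preprint, 2016.

\bibitem{DZ} R. Dvornicich and U. Zannier, Cyclotomic Diophantine problems
(Hilbert irreducibility and invariant sets for polynomial maps), \emph{Duke
Math. J.} 139 (2007), 527--554.

\bibitem{Friedgut} E. Friedgut, Boolean functions with low average sensitivity
depend on few coordinates, \emph{Combinatorica} 18 (1998), 27--35.

\bibitem{IMPW} M. I. M. Ishak, M. J. Mossinghoff, C. Pinner and B. Wiles, Lower
bounds for heights in cyclotomic extensions, \emph{J. Number Theory} 130 (2010),
1408--1424.

\bibitem{KKMPSU} S. Kudekar, S. Kumar, M. Mondelli, H. D. Pfister,
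E. \c{S}a\c{s}o\u{g}lu and R. Urbanke, Reed--Muller codes achieve capacity on
erasure channels, \emph{IEEE Trans. Inform. Theory} 63 (2017), 4298--4316.

\bibitem{Laurent} M. Laurent, \'Equations diophantiennes exponentielles,
\emph{Invent. Math.} 78 (1984), 299--327.

\bibitem{Lawton} W. M. Lawton, A problem of Boyd concerning geometric means of
polynomials, \emph{J. Number Theory} 16 (1983), 356--362.

\bibitem{Loxton} J. H. Loxton, On the maximum modulus of cyclotomic integers,
\emph{Acta Arith.} 22 (1972), 69--85.

\bibitem{MOS} J. McKee, B.-K. Oh and C. Smyth, The Cassels heights of cyclotomic
integers, arXiv:2007.00270.

\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge
University Press, 2014.

\bibitem{Okazaki} M. Okazaki, The Northcott number of
$\Q^{\mathrm{ab}}\setminus\mu$, arXiv:2612.16317.

\bibitem{OW} D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for
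actions of amenable groups, \emph{J. Analyse Math.} 48 (1987), 1--141.

\bibitem{Robinson} R. M. Robinson, Some conjectures about cyclotomic integers,
\emph{Math. Comp.} 19 (1965), 210--217.

\bibitem{Schinzel} A. Schinzel, On the product of the conjugates outside the
unit circle of an algebraic number, \emph{Acta Arith.} 24 (1973), 385--399.

\bibitem{Smyth1} C. J. Smyth, On the product of the conjugates outside the unit
circle of an algebraic integer, \emph{Bull. London Math. Soc.} 3 (1971),
169--175.

\bibitem{Smyth2} C. J. Smyth, Closed sets of Mahler measures, \emph{Proc. Amer.
Math. Soc.} 146 (2018), 2359--2372.

\bibitem{SZ} F. Stan and A. Zaharescu, Siegel's trace problem and character
values of finite groups, \emph{J. Reine Angew. Math.} 637 (2009), 217--234.

\bibitem{Yuan} X. Yuan, Big line bundles over arithmetic varieties,
\emph{Invent. Math.} 173 (2008), 603--649.

\end{thebibliography}
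\end{document}
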